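# Asymptotically Sharp Constants for Singular Integrals in UMD Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the norm of a Calderón–Zygmund operator on $L^p(\mathbb R^n;X)$, where $X$ is a fixed UMD space and $p$ tends to $1$ or $\infty$. The classical upper bound is $p^*=\max\{p,p/(p-1)\}$ times a constant depending on $X$. We show that $X$ has no effect on the leading term. If $X$ has type $\alpha>1$ and $p\ge2$, the vector-valued norm exceeds the scalar norm by $O(p^{1/\alpha})$, and a dual estimate holds for $p\le2$. Consequently, in every nonzero UMD space the UMD constant is asymptotic to $p^*$ and the norm of the Hilbert transform is asymptotic to $2p^*/\pi$. We also construct examples showing that the order $p^{1/\alpha}$ is optimal for every $\alpha\in(1,2]$.

*Keywords*: UMD constant, Hilbert transform, Calderón–Zygmund operator, Martingale type, Sharp maximal function, Best constants

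## 1 Introduction

This paper concerns the best constants in the basic inequalities of vector-valued harmonic analysis. A Banach space $X$ is a UMD space if martingale transforms are bounded on $L^p(X)$ for $1<p<\infty$. By theorems of Burkholder (1983) and Bourgain (1983), this happens exactly when the Hilbert transform is bounded on $L^p(\mathbb R;X)$. The two best constants are denoted by $\beta_p(X)$ and $\hbar_p(X)$.

For scalar functions, Burkholder (1984) and Pichorides (1972) found that these constants are $p^*-1$ and $\cot(\pi/2p^*)$. For a general space, extrapolation gives
$$p^*-1\le\beta_p(X)\le C\beta_2(X)\,p^*,$$
and a similar estimate for $\hbar_p(X)$. This fixes the order of growth in $p$. It leaves a gap in the leading coefficient, and the gap is unbounded as $X$ varies. We determine that coefficient for every UMD space.

Our method compares the norm of $Tf$ with the image under $T$ of a single scalar function. We smooth the norm of $X$ at a slowly varying scale, evaluate its derivative at $Tf$, and apply the resulting functional to $f$. The error in this comparison has small mean oscillation on every cube, and a stopping argument at each level converts this into an $L^p$ estimate.

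*Contributions.* First, for every Calderón–Zygmund operator $T$ and every UMD space $X$ of type $\alpha>1$, we prove
$$\|T\|_{L^p(X)\to L^p(X)}\le\|T\|_{L^p\to L^p}+C_{T,X,\alpha}\,p^{1/\alpha},\qquad p\ge2.$$
The scalar norm has coefficient one, and its value need not be known. Second, we deduce that every nonzero UMD space satisfies
$$\frac{\beta_p(X)}{p^*}\to1,\qquad\frac{\hbar_p(X)}{p^*}\to\frac2\pi\qquad\text{as }p^*\to\infty,$$
at a rate controlled by $\beta_2(X)$ alone. Third, we show that the error term has the optimal order. In particular, there is a space isomorphic to a Hilbert space for which $\beta_p(X)-(p-1)$ is comparable to $\sqrt p$.

*Related literature.* The scalar constants are known to persist in Hilbert spaces and, by interpolation, in $L^q$ when $q$ lies between $2$ and $p$; see Hytönen, van Neerven, Veraar and Weis (2016) for the general theory. Randrianantoanina (2002) finds the order of the UMD constants of Schatten classes. Geiss, Montgomery-Smith and Saksman (2010) identify $\beta_p(X)$ with the norm of a singular integral. Qiu (2012) proves exponential growth of UMD constants for iterated Lebesgue spaces.

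Whether $\hbar_p(X)$ and $\beta_p(X)$ are linearly comparable was a long-standing problem, discussed in Burkholder (2001). Lorist and van Neerven (2026) show that, for fixed $p$ and varying $X$, the known quadratic bounds are sharp in both directions. We fix $X$ and vary $p$, and find that the ratio always tends to $2/\pi$. To our knowledge, even the existence of the limits above was not known for general UMD spaces. The techniques we borrow are credited where they are used.

*Organization.* Section 2 gives the setting and the results we quote. Section 3 states the problem and an auxiliary control problem. Section 4 contains the estimates needed for the comparison theorem, which is proved in Section 5. Section 6 gives the examples, and Section 7 concludes.

## 2 Setting

Let $X\ne\{0\}$ be a Banach space over $\mathbb K=\mathbb R$ or $\mathbb C$, and write $p'=p/(p-1)$. The UMD constant $\beta_p(X)$ is the least constant such that
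$$\Big\|\sum_k\varepsilon_kd_k\Big\|_{L^p(X)}\le\beta_p(X)\Big\|\sum_kd_k\Big\|_{L^p(X)}$$
for all finite martingale difference sequences and all signs $\varepsilon_k=\pm1$. By convexity, numbers $\varepsilon_k\in[-1,1]$ may also be used.

We equip $\mathbb R^n$ with the maximum norm. All cubes have sides parallel to the axes.

**Assumption 1.** The operator $T$ is bounded on $L^2(\mathbb R^n;\mathbb K)$. For bounded, compactly supported $f$ and almost every $x\notin\operatorname{supp}f$, we have $Tf(x)=\int K(x,y)f(y)\,dy$. For some $\delta\in(0,1]$, the kernel satisfies $|K(x,y)|\le A_K|x-y|^{-n}$ and
$$|K(x,y)-K(z,y)|+|K(y,x)-K(y,z)|\le A_K\frac{|x-z|^\delta}{|x-y|^{n+\delta}}\quad\text{if }|x-y|\ge2|x-z|.$$

Let $N_p(T;X)$ be the norm of $T\otimes I_X$ on $L^p(\mathbb R^n;X)$, and let $N_p(T)=N_p(T;\mathbb K)$. The scalar norm is finite for $1<p<\infty$, and $N_p(T)\le N_p(T;X)$.

For $\alpha\in(1,2]$, the martingale type constant $\tau_\alpha(X)\ge1$ is the least $\tau$ such that
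$$\mathbb E\Big\|\sum_kd_k\Big\|^\alpha\le\tau^\alpha\sum_k\mathbb E\|d_k\|^\alpha$$
for all finite mean-zero martingale difference sequences.

**Assumption 2.** The numbers $A=A_K+N_2(T;X)$ and $\tau=\tau_\alpha(X)$ are finite.

We use the following known results. Those without a separate citation can be found in Hytönen et al. (2016).

- **(F1)** If $X$ is UMD and $T$ satisfies Assumption 1, then $N_2(T;X)<\infty$ (Figiel, 1990).
- **(F2)** A UMD space has martingale type $\alpha$ for some $\alpha>1$. It has martingale type $\alpha$ whenever it has Rademacher type $\alpha$.
- **(F3)** We have $\beta_p(X)=\beta_{p'}(X^*)$. With an absolute constant $C$, we also have $\hbar_2(X)\le C\beta_2(X)^2$ and $\beta_p(X)\le C(p/q+p'/q')\beta_q(X)$.
- **(F4)** If $R_1,R_2$ are the Riesz transforms on $\mathbb R^2$, then $N_p(R_1^2-R_2^2;X)=\beta_p(X)$ (Geiss et al., 2010).
- **(F5)** There is an absolute constant $\kappa\ge2$ such that every UMD space $X$ has cotype $\kappa\beta_2(X)$ with constant at most $\kappa$ (Hytönen, Li and Naor, 2016).

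By (F1) and (F2), every UMD space satisfies Assumption 2 for some $\alpha$.

For a Banach-valued function $\phi$ and a cube $Q$, let $\phi_Q$ be its mean over $Q$, and put
$$\|\phi\|_{r,Q}=\Big(\frac1{|Q|}\int_Q\|\phi\|^r\Big)^{1/r},\qquad\operatorname{osc}_Q\phi=\inf_c\|\phi-c\|_{1,Q}.$$
The maximal functions are $M\phi(x)=\sup_{Q\ni x}\|\phi\|_{1,Q}$ and $M^\#\phi(x)=\sup_{Q\ni x}\operatorname{osc}_Q\phi$. The letter $C$ denotes constants depending only on $n$ and $\delta$. In statements about $\beta_p$ and $\hbar_p$ it is absolute.

## 3 Extension Problem

### 3.1 Scalar Benchmark

The scalar values are
$$\beta_p(\mathbb K)=p^*-1,\qquad\hbar_p(\mathbb K)=\cot\frac{\pi}{2p^*}.\tag{1}$$
Suppose that one functional $j\in X^*$ of norm one satisfied $\|Tf(x)\|=\operatorname{Re}\langle j,Tf(x)\rangle$ for all $x$. Since $j$ commutes with $T$, we would have
$$\|Tf(x)\|=\operatorname{Re}T\big(\langle j,f\rangle\big)(x),\tag{2}$$
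and hence $\|Tf\|_p\le N_p(T)\|f\|_p$.

### 3.2 Values in a Banach Space

In general the norming functional varies with $x$, and it need not depend continuously on $Tf(x)$.

**Problem 1 (Extension problem).** For fixed $T$ and $X$, estimate $N_p(T;X)-N_p(T)$ as $p^*\to\infty$.

To obtain an approximate form of (2), we need a smooth substitute for the norm whose Lipschitz constant is still one. We use a variant of the renorming construction of Pisier (1975).

**Problem 2 (Control problem).** For $x\in X$, consider
$$\Phi(x)=\sup\Big\{\mathbb E\Big\|x+\sum_kd_k\Big\|-\tau^\alpha\sum_k\mathbb E\|d_k\|^\alpha\Big\},$$
where the supremum is over all finite, finitely valued, mean-zero martingale difference sequences.

## 4 Analysis of Problem 2 and Oscillation Estimates

We begin with the properties of the value function.

**Lemma 4.1.** The function $\Phi$ is convex and $\|x\|\le\Phi(x)\le\|x\|+1$. There is a map $j$ from $X$ into the unit ball of $X^*$ such that
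$$0\le\Phi(x+h)-\Phi(x)-\operatorname{Re}\langle j(x),h\rangle\le2\tau^\alpha\|h\|^\alpha,\tag{3}$$
$$\|j(x)-j(y)\|\le8\tau^\alpha\|x-y\|^{\alpha-1}.\tag{4}$$
Moreover, for $0<\rho_1\le\rho_2$,
$$0\le\rho_2\Phi(x/\rho_2)-\rho_1\Phi(x/\rho_1)\le\rho_2-\rho_1.\tag{5}$$

**Proof.** The zero sequence gives $\Phi(x)\ge\|x\|$. If $s=\tau(\sum_k\mathbb E\|d_k\|^\alpha)^{1/\alpha}$, the payoff in Problem 2 is at most $\|x\|+s-s^\alpha\le\|x\|+1$. As a supremum of convex $1$-Lipschitz functions, $\Phi$ is convex and $1$-Lipschitz. It therefore has a subgradient $\operatorname{Re}j(x)$ at each point, with $\|j(x)\|\le1$.

Take a first step $\pm h$ with equal probabilities, and continue with nearly optimal sequences from $x\pm h$. This gives
$$\Phi(x+h)+\Phi(x-h)-2\Phi(x)\le2\tau^\alpha\|h\|^\alpha.$$
Together with the subgradient inequalities for $h$ and $-h$, this proves (3).

If $\|h\|=\|x-y\|$, the subgradient inequalities at $x$ and $y$ and (3) yield
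$$\operatorname{Re}\langle j(y)-j(x),h\rangle\le\Phi(y+h)-\Phi(x)-\operatorname{Re}\langle j(x),y+h-x\rangle\le8\tau^\alpha\|x-y\|^\alpha.$$
Taking the supremum over $h$ gives (4).

Finally, $\rho\mapsto\rho\Phi(x/\rho)$ is convex on $(0,\infty)$ and lies between $\|x\|$ and $\|x\|+\rho$. All its slopes therefore belong to $[0,1]$. $\square$

Next we need the inequality of Fefferman and Stein (1972) with linear dependence on $p$. We include the standard level-by-level argument, in the manner of Garsia (1973).

**Lemma 4.2.** If $p\ge2$ and $\phi\in L^p$ is Banach-valued, then $\|\phi\|_p\le Cp\|M^\#\phi\|_p$.

**Proof.** Taking the pointwise norm does not increase oscillations, so assume $\phi\ge0$. Let $M_d$ be the dyadic maximal operator. For $t>0$, the set $\{M_d\phi>t\}$ is the union of the maximal dyadic cubes $Q$ with $\phi_Q>t$. Outside it, $\phi\le t$ almost everywhere. The parent $\widehat Q$ of such a cube has mean at most $t$, so
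$$\int_Q(\phi-t)_+\le\int_{\widehat Q}|\phi-\phi_{\widehat Q}|\le2^{n+1}\int_QM^\#\phi.$$
Sum over $Q$, multiply by $p(p-1)t^{p-2}$, and integrate in $t$. The Hölder and Doob inequalities give
$$\|\phi\|_p^p\le2^{n+1}p\int(M_d\phi)^{p-1}M^\#\phi\le2^{n+1}p\,(p')^{p-1}\|\phi\|_p^{p-1}\|M^\#\phi\|_p.$$
Since $(p')^{p-1}\le e$, the lemma follows. $\square$

The smoothness of the kernel enters through the following classical estimate.

**Lemma 4.3.** Let $\phi$ be bounded and compactly supported, with values in $\mathbb K$ or in a finite-dimensional subspace of $X$. For every cube $Q$,
$$\inf_c\|T\phi-c\|_{2,Q}\le CA\sum_{k\ge1}2^{-k\delta}\|\phi\|_{2,2^kQ}.$$

**Proof.** The $L^2$ bound gives $\|T(\phi\mathbf 1_{2Q})\|_{2,Q}\le2^{n/2}A\|\phi\|_{2,2Q}$. Let $x_Q$ be the center of $Q$, and take $c=\int_{(2Q)^c}K(x_Q,y)\phi(y)\,dy$. For almost every $x\in Q$, Assumption 1 bounds the contribution of $2^kQ\setminus2^{k-1}Q$ to $T\phi(x)-c$ by $CA_K2^{-k\delta}\|\phi\|_{1,2^kQ}$. Sum over $k\ge2$. $\square$

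The last lemma supplies the scale at which we smooth the norm. It gives a majorant with relative oscillation of order $1/p$.

**Lemma 4.4.** Let $p\ge8$, and let $h\in L^p(\mathbb R^n)$ be nonnegative and nonzero. Put
$$m=\big(M(h^{p/2})\big)^{2/p},\qquad\mu_Q=\inf_Qm>0.$$
Then $h\le m$ almost everywhere and $\|m\|_p\le C\|h\|_p$. For all cubes $Q\subset Q'$,
$$\|h\|_{4,Q'}\le\mu_Q,\qquad\|m/\mu_Q-1\|_{2,Q}\le C/p.\tag{6}$$

**Proof.** The first two claims follow from Lebesgue differentiation and the $L^2$ bound for $M$. Since $p/2\ge4$, we have $\|h\|_{4,Q'}\le\|h\|_{p/2,Q'}\le\mu_Q$.

Coifman and Rochberg (1980) show that the mean of $(M\psi)^{1/2}$ over any cube is at most $C$ times its infimum there. With $\psi=h^{p/2}$, this bounds the mean of $(m/\mu_Q)^{p/4}$ over $Q$ by $C$. For $y\ge1$, Bernoulli's inequality gives $y^{p/8}\ge p(y-1)/8$. Squaring and averaging with $y=m/\mu_Q$ proves the last estimate. $\square$

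## 5 Comparison Theorem and Limits of the Constants

We can now answer Problem 1.

**Theorem 5.1.** Under Assumptions 1 and 2, for every $p\ge2$,
$$N_p(T)\le N_p(T;X)\le N_p(T)+CA\,\tau_\alpha(X)\,p^{1/\alpha}.\tag{7}$$
If $\tau_\alpha(X^*)<\infty$ is assumed in place of $\tau_\alpha(X)<\infty$, then for $1<p\le2$,
$$N_p(T)\le N_p(T;X)\le N_p(T)+CA\,\tau_\alpha(X^*)\,(p')^{1/\alpha}.\tag{8}$$

**Proof.** The transpose $T^t$ satisfies Assumption 1, and $N_p(T;X)=N_{p'}(T^t;X^*)$. Thus (8) follows from (7). We prove the upper bound in (7) in four steps.

Let $f\ne0$ be a simple $X$-valued function with compact support, and put $g=Tf$. By the scalar theory, $g\in L^p(X)$.

**(Step 1)** *A preliminary bound.*

Lemma 4.3 gives $M^\#g\le CA(M\|f\|^2)^{1/2}$. For $p\ge8$, Lemma 4.2 and the maximal theorem therefore give
$$\|g\|_p\le CAp\|f\|_p.\tag{9}$$
By interpolation, $N_p(T;X)\le CA$ for $2\le p\le8$, which proves (7) in that range. From now on $p\ge8$.

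Apply Lemma 4.4 to the function $h(x)=\|f(x)\|+\|g(x)\|/(Ap)$. By (9), the majorant satisfies
$$\|m\|_p\le C\|f\|_p,\qquad\|g(x)\|\le Ap\,m(x)\quad\text{a.e.}\tag{10}$$
Define
$$L=\tau Ap^{1/\alpha},\qquad\eta=\frac AL,\qquad u=\frac g{Lm}.$$
These choices give
$$L\tau^\alpha\eta^\alpha=A\tau^\alpha\eta^{\alpha-1}=L/p.\tag{11}$$

**(Step 2)** *For every cube $Q$ and every $k\ge1$,*
$$\Big\|\frac g{L\mu_Q}-u_Q\Big\|_{2,Q}\le C\eta,\qquad\|u-u_Q\|_{4,2^kQ}\le Ck\eta.\tag{12}$$

By Lemma 4.3 and (6), the function $g/(L\mu_Q)$ is within $C\eta$ of a constant in the norm $\|\cdot\|_{2,Q}$. By (10), $\|u(x)\|\le p\eta$ almost everywhere. Hence (6) also gives
$$\Big\|\frac g{L\mu_Q}-u\Big\|_{2,Q}=\big\|u\,(m/\mu_Q-1)\big\|_{2,Q}\le C\eta.$$
These two facts imply the first estimate in (12), and also $\|u-u_Q\|_{2,Q}\le C\eta$.

Since $Q$ is arbitrary, $u$ has BMO norm at most $C\eta$. The John–Nirenberg inequality, which holds in every Banach space, gives $\|u-u_{2^kQ}\|_{4,2^kQ}\le C\eta$. The means over consecutive dilates of $Q$ differ by at most $C\eta$. This proves the second estimate.

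**(Step 3)** *The real-valued function*
$$R=Lm\,\Phi(u)-\operatorname{Re}T\big(\langle j(u),f\rangle\big)$$
*belongs to $L^p$ and satisfies*
$$M^\#R\le C\frac Lp\,m.\tag{13}$$

By (4), $j$ is continuous, so $\langle j(u),f\rangle$ is measurable. It is also bounded and compactly supported. Since $0\le Lm\Phi(u)\le\|g\|+Lm$, we have $R\in L^p$.

Fix a cube $Q$. Write $\mu=\mu_Q$, $\tilde u=g/(L\mu)$ and $j_0=j(u_Q)$. The constant functional $j_0$ commutes with $T$, so $R=E_1+E_2+E_3$, where
$$
\begin{aligned}
E_1&=Lm\,\Phi\Big(\frac g{Lm}\Big)-L\mu\,\Phi\Big(\frac g{L\mu}\Big),\\
E_2&=L\mu\big(\Phi(\tilde u)-\operatorname{Re}\langle j_0,\tilde u\rangle\big),\\
E_3&=\operatorname{Re}T\big(\langle j_0-j(u),f\rangle\big).
\end{aligned}
$$

On $Q$, (5) gives $0\le E_1\le L(m-\mu)$. By (6),
$$\operatorname{osc}_QE_1\le CL\mu/p.$$

By (3), $E_2$ differs from the constant $L\mu(\Phi(u_Q)-\operatorname{Re}\langle j_0,u_Q\rangle)$ by at most $2L\mu\tau^\alpha\|\tilde u-u_Q\|^\alpha$. Since $\alpha\le2$, (12) gives
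$$\operatorname{osc}_QE_2\le CL\mu\tau^\alpha\eta^\alpha.$$

For the last term, we use Hölder's inequality, followed by (4), (6) and (12). Since $0<\alpha-1\le1$,
$$\big\|\langle j_0-j(u),f\rangle\big\|_{2,2^kQ}\le8\tau^\alpha\|u-u_Q\|_{4,2^kQ}^{\alpha-1}\,\|f\|_{4,2^kQ}\le Ck\tau^\alpha\eta^{\alpha-1}\mu.$$
Lemma 4.3 and the convergence of $\sum_kk2^{-k\delta}$ now give
$$\operatorname{osc}_QE_3\le CA\mu\tau^\alpha\eta^{\alpha-1}.$$

By (11), each of the three bounds is at most $CL\mu/p$. Since $\mu\le m(x)$ for $x\in Q$, (13) follows.

**(Step 4)** *Conclusion.*

Lemma 4.2, (10) and (13) give $\|R\|_p\le CL\|f\|_p$. Pointwise, $\|g\|\le Lm\Phi(u)$ and $|\langle j(u),f\rangle|\le\|f\|$. Therefore
$$\|g\|_p\le\big\|T\big(\langle j(u),f\rangle\big)\big\|_p+\|R\|_p\le\big(N_p(T)+CL\big)\|f\|_p.$$
The functions $f$ considered are dense in $L^p(X)$, so (7) is proved. $\square$

**Remark 5.1.** The estimate of $E_3$ follows the pattern of Strömberg's sharp-function proof of the commutator theorem; see Janson (1978). Here the symbol $j(u)$ is built from $Tf$ itself, and its oscillation tends to zero as $p$ grows.

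We next pass to the limit in $p$.

**Theorem 5.2.** Let $X\ne\{0\}$ be a UMD space.

(a) For every $T$ satisfying Assumption 1, $N_p(T;X)=N_p(T)+o(p^*)$ as $p\to1$ or $p\to\infty$. In particular,
$$\lim_{p^*\to\infty}\frac{\beta_p(X)}{p^*}=1,\qquad\lim_{p^*\to\infty}\frac{\hbar_p(X)}{p^*}=\lim_{p^*\to\infty}\frac{\hbar_p(X)}{\beta_p(X)}=\frac2\pi.$$

(b) If $X$ has type $\alpha\in(1,2]$, then for $p\ge2$,
$$p-1\le\beta_p(X)\le p-1+C\beta_2(X)\tau_\alpha(X)\,p^{1/\alpha}.\tag{14}$$

(c) Let $\beta=\beta_2(X)$ and $0<\varepsilon\le1$. If $\log p^*\ge C\beta\log(2\beta/\varepsilon)$, then
$$\beta_p(X)\le p^*-1+\varepsilon p^*,\qquad\hbar_p(X)\le\cot\frac\pi{2p^*}+\varepsilon p^*.$$

**Proof.** By (F1)–(F3), both (7) and (8) apply with some $\alpha>1$. This proves the first assertion of (a). The limits follow from (1) on taking for $T$ the Hilbert transform and the operator in (F4). For the latter, $A\le C\beta_2(X)$, which gives (b).

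For (c), put $r=\kappa\beta$. Apply (F5) pointwise to a martingale difference sequence, and remove the random signs with the UMD inequality in $L^r$. By (F3), both $X$ and $X^*$ then satisfy
$$\Big(\sum_k\mathbb E\|d_k\|^r\Big)^{1/r}\le C\beta^2\Big\|\sum_kd_k\Big\|_{L^r}.$$
By the duality of martingale type and cotype, $\tau_{r'}(X)$ and $\tau_{r'}(X^*)$ are at most $C\beta^2$. For both operators, $A\le C\beta^2$. The error in Theorem 5.1 is thus at most $C\beta^4(p^*)^{1-1/(\kappa\beta)}$, and (c) follows. $\square$

## 6 Examples

In this section we show that the error term in (14), and hence in (7), cannot be improved. All spaces are real. We start from the extremal martingale of Burkholder (1984) and attach to it a sequence of disjointly supported variables.

**Lemma 6.1.** Let $p\ge2$, $\alpha\in(1,2]$ and $\varepsilon>0$. On some finite filtered probability space there exist:

- a nonzero real martingale starting at zero, with terminal value $\varphi$;
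- a transform of it by deterministic signs, with terminal value $\gamma$;
- deterministic times $n_0<\dots<n_{N-1}$ and disjointly supported variables $0\le a_i\le|\varphi|$,

such that, with $\bar a_i=\mathbb E[a_i\mid\mathcal F_{n_i}]$ and $S=(\sum_i\bar a_i^\alpha)^{1/\alpha}$,
$$\|S\|_p\ge(1-\varepsilon)\frac{p^{1/\alpha}}9\|\varphi\|_p,\qquad\big\||\gamma|+S\big\|_p\ge(1-\varepsilon)\Big(p-1+\frac{p^{1/\alpha}}9\Big)\|\varphi\|_p.$$

**Proof.** Fix an integer $\ell\ge1$ and put $\theta=1/(2p\ell)$. We describe the martingale with terminal value $(\varphi,1+\gamma)$, which starts at $(0,1)$. A round that starts at $(0,x)$ has two steps. Write $x_+=(1+2\theta)x$.

1. The pair moves to $(x/p,\,x-x/p)$ and stops, or it moves to $(-\theta x,\,x+\theta x)$.
2. In the second case, it moves to $(-x_+/p,\,x_+-x_+/p)$ and stops, or it moves to $(0,x_+)$.

The probabilities are determined by the martingale property, and the transforming signs are $-1$ and $+1$. On stopping, $1+\gamma=(p-1)|\varphi|$. The probability of surviving one round is
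$$\sigma=\frac1{1+p\theta}\Big(1-\frac{p\theta}{1+2\theta}\Big)=1-\frac1\ell+O(\ell^{-2}).$$

Run $N$ blocks of $\ell$ rounds. Block $i$ starts at time $n_i=2i\ell$, at the level $y_i=(1+2\theta)^{i\ell}$. Let $D_i$ be the event of stopping in block $i$, and put $a_i=(y_i/p)\mathbf 1_{D_i}$. On $D_i$ we have $y_i/p\le|\varphi|\le y_{i+1}/p$. Outside these events, $\varphi=0$.

As $\ell\to\infty$, we have $\sigma^\ell\to e^{-1}$ and $y_i^p\to e^i$. Given $N$, we can therefore choose $\ell$ so that $1-\sigma^\ell\ge1/2$ and
$$\tfrac12p^{-p}\le\mathbb E\big[|\varphi|^p\mathbf 1_{D_i}\big]\le2p^{-p},\qquad0\le i<N.\tag{15}$$

Suppose that $k\ge p$ and $k-p\le i\le k$. On $D_k$,
$$\bar a_i=(1-\sigma^\ell)\frac{y_i}p\ge\frac{e^{-(p+1)/p}\,y_{k+1}}{2p}\ge\frac{|\varphi|}9.$$
There are at least $p$ such indices $i$, so $S\ge p^{1/\alpha}|\varphi|/9$ on $D_k$.

By (15), as $N\to\infty$ the blocks $k<p$ carry a vanishing fraction of $\mathbb E|\varphi|^p$. Also $\|\varphi\|_p\to\infty$, so the additive constant in $1+\gamma$ is negligible. Both inequalities follow for large $N$. $\square$

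We now insert independent martingales at the times $n_i$. This device comes from Bourgain's (1986) proof of Stein's inequality, and is also used by Qiu (2012).

**Theorem 6.1.**

(a) For every $\alpha\in(1,2]$ there is a UMD space $X_\alpha$ of type $\alpha$, isomorphic to $\mathbb R\oplus\ell^\alpha(\ell^2)$, such that
$$\beta_p(X_\alpha)\ge p-1+\tfrac19p^{1/\alpha}\qquad\text{for all }p\ge2.$$

(b) For $1<q\le2\le p$,
$$\max\big\{p-1,\ \tfrac19(q'-1)p^{1/q}\big\}\le\beta_p(\ell^q)\le p-1+Cq'p^{1/q}.$$

**Proof.** (a) Let $Z$ be a Hilbert space with an orthonormal basis $(e_\nu)$ indexed by finite strings of signs. For $r\ge1$ and $\omega\in\{\pm1\}^r$, define the unit vectors
$$v(\omega)=\frac1{\sqrt r}\sum_{k=1}^r(-1)^k\omega_ke_{(\omega_1,\dots,\omega_{k-1})},\qquad w(\omega)=\frac1{\sqrt r}\sum_{k=1}^r\omega_ke_{(\omega_1,\dots,\omega_{k-1})}.$$
For uniform $\omega$, the vector $v$ is the terminal value of a mean-zero martingale, and $w$ is its transform by the signs $(-1)^k$.

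Define a seminorm on $Z$ by $[z]=\sup_{\omega'}|\langle z,w(\omega')\rangle|$, where $\omega'$ ranges over strings of all positive lengths. Then $[z]\le\|z\|_Z$ and $[w(\omega)]=1$. If $\omega'$ has length $s$, then $\sqrt{rs}\,\langle v(\omega),w(\omega')\rangle$ is an alternating sum of ones over the common initial segment, plus at most one further term $\pm1$. Hence
$$[v(\omega)]\le2/\sqrt r.\tag{16}$$

Let $X_\alpha$ be $\mathbb R\oplus\ell^\alpha(Z)$ with the norm
$$\|(t,z)\|=\max\Big\{|t|+\Big(\sum_i[z_i]^\alpha\Big)^{1/\alpha},\ \|z\|_{\ell^\alpha(Z)}\Big\}.$$
This norm lies between $\max\{|t|,\|z\|_{\ell^\alpha(Z)}\}$ and twice that quantity. Thus $X_\alpha$ is UMD and has type $\alpha$.

Take the variables of Lemma 6.1 and independent uniform strings $\omega^{(i)}$ of length $r$. Reveal the signs of $\omega^{(i)}$ one at a time, in $r$ extra steps immediately after time $n_i$. Consider the martingale with terminal value
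$$F=\big(\varphi,\,(a_iv(\omega^{(i)}))_i\big).$$
Its $i$th component in $Z$ is zero until time $n_i$. During the extra steps that follow, this component equals $\bar a_i$ times the partial sums of $v(\omega^{(i)})$, and no other component moves. Afterwards its increments are scalar multiples of $v(\omega^{(i)})$.

Use the original signs at the original steps, and $(-1)^k$ at the $k$th extra step of each insertion. The transform has terminal value
$$G=\big(\gamma,\,(\bar a_iw(\omega^{(i)})+b_iv(\omega^{(i)}))_i\big),$$
where the $b_i$ are random variables on the original finite space and do not depend on $r$. By (16) and the disjointness of the $a_i$,
$$\|F\|\le\Big(1+\frac2{\sqrt r}\Big)|\varphi|,\qquad\|G\|\ge|\gamma|+S-\frac2{\sqrt r}\sum_i|b_i|.$$
Let $r\to\infty$, apply Lemma 6.1, and then let $\varepsilon\to0$.

(b) By Fubini's theorem, $\beta_q(\ell^q)=q'-1$, so $\beta_2(\ell^q)\le Cq'$ by (F3). The inequality of von Bahr and Esseen (1965) gives $\tau_q(\ell^q)^q\le2$. The upper bound follows from (14).

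For the lower bound, recall that Burkholder's constant is already sharp for mean-zero martingales on sign cubes. Choose such a martingale on $\{\pm1\}^r$, with terminal value $\psi$ and transform $\chi$, so that $\|\psi\|_q=1$ and $\|\chi\|_q\ge q'-1-\varepsilon$. Define the translates
$$v(\omega)=\psi(\omega\,\cdot),\qquad w(\omega)=\chi(\omega\,\cdot)$$
in $L^q(\{\pm1\}^r)$. Their norms do not depend on $\omega$, and $w$ is a transform of $v$.

Repeat the construction in (a) with $\alpha=q$. Omit the real coordinate, use the signs defining $\chi$ at the extra steps, and use the multiplier zero at the original steps. The resulting martingales take values in a space isometric to a subspace of $\ell^q$, with $\|F\|\le|\varphi|$ and $\|G\|=\|\chi\|_qS$. Lemma 6.1 completes the proof. $\square$

**Remark 6.1.** By (b), the inequality $\beta_p(\ell^q)\le2p$ forces $\log p\ge q'\log((q'-1)/18)$. Since $\beta_2(\ell^q)\le Cq'$, the threshold $\beta\log\beta$ in Theorem 5.2(c) has the optimal order for fixed $\varepsilon$.

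The exponent is also optimal within each isomorphism class.

**Corollary 6.1.** Let $X$ be an infinite-dimensional real UMD space, and let $\alpha$ be the supremum of its types. Let $B_p$ be the supremum of $\beta_p(X,|\cdot|)$ over all norms satisfying $\|x\|\le|x|\le5\|x\|$. Then
$$B_p=p-1+p^{1/\alpha+o(1)}\qquad\text{as }p\to\infty.$$

**Proof.** For the upper bound, apply (14) with each type below $\alpha$. The constants are uniform over the norms in question.

For the lower bound, choose a finite-dimensional subspace $Y\subset X_\alpha$ with $\beta_p(Y)\ge p-1+p^{1/\alpha}/10$. The space $X_\alpha$ is $4$-isomorphic to the $\ell^\alpha$-sum of $\mathbb R$ and $\ell^\alpha(Z)$, which embeds isometrically in $L^\alpha$. By Maurey and Pisier (1976), every finite-dimensional subspace of $L^\alpha$ embeds in $X$ with distortion arbitrarily close to one.

We may thus regard $Y$ as a subspace of $X$ with $\|y\|\le\|y\|_Y\le5\|y\|$. The formula
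$$|x|=\inf_{y\in Y}\big(\|y\|_Y+5\|x-y\|\big)$$
defines an admissible norm on $X$ that extends $\|\cdot\|_Y$. Hence $B_p\ge\beta_p(Y)$. $\square$

## 7 Concluding Remarks

We have shown that extending a Calderón–Zygmund operator to a fixed UMD space changes its $L^p$ norm by $o(p^*)$. The constants of Burkholder and Pichorides are therefore asymptotically sharp in every nonzero UMD space. The geometry of the space appears in the error term, whose worst-case exponent is determined by type.

The lower bounds of Section 6 concern martingale transforms, or equivalently the operator $R_1^2-R_2^2$. We have not shown that the error $p^{1/\alpha}$ is optimal for the Hilbert transform, and we do not determine exact constants at a fixed exponent.
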